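\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}

\title[Landau damping in a magnetic field]{The Hartree equation with a constant magnetic field: Nonlinear Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long time behavior of the Hartree equation for infinitely many electrons in $\R^3$, with a constant magnetic field and a screened Coulomb interaction. The stationary solutions are obtained from a Fermi sea or a Fermi--Dirac state by adding arbitrarily small power law tails, which are Lorentzian along the field. Every small localized perturbation of size $\eps$ decays like $1/t$ up to time $e^{c/\eps}$. For almost every value of the coupling and screening constants, small axisymmetric perturbations decay for all time and scatter after a logarithmic phase correction. All Landau levels are kept, and the coupling is not assumed to be weak. The proof combines a linear estimate without loss, a local decay estimate for Bernstein waves, and a cancellation in the quadratic term.
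\end{abstract}
\maketitle

\section{Introduction}

Consider electrons which move in a constant magnetic field $(0,0,b)$, $b>0$, and interact through a pair potential $w$. We write the points of $\R^3$ as $(x,z)\in\R^2\times\R$ and ignore spin. Up to an additive constant, the one particle Hamiltonian is
\[
 h=H+p^2,\qquad H=(-i\nabla_x-\mathbf A)^2-b,\qquad p=-i\partial_z,\qquad \mathbf A=\tfrac b2(-x^2,x^1).
\]
In the mean field approximation the density matrix obeys the Hartree equation
\begin{equation}\label{hartree}
 i\,\partial_t\Gamma=[h+w*\rho_\Gamma,\Gamma],\qquad \rho_\Gamma(x,z)=\Gamma(x,z;x,z).
\end{equation}
We take the screened Coulomb potential, whose Fourier transform is
\[
 \hat w(\xi,k)=\frac{q}{\mu^2+|\xi|^2+k^2},\qquad q,\mu>0 .
\]
A dilation reduces every field strength to $b=1/2$, which we assume from now on. Then $H=\sum_{n\ge0}n\,\Pi_n$, where $\Pi_n$ projects onto the $n$-th Landau level. We are interested in a gas of positive density, so $\Gamma$ is not of trace class.

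Without a magnetic field, the study of this problem was started by Lewin and Sabin. They proved well-posedness near homogeneous stationary solutions \cite{LS15}, and then showed in two dimensions that small perturbations disperse \cite{LS14}. Such asymptotic stability is the quantum version of Landau damping \cite{MV11}, and it is now known in many situations \cite{CHP18,CdS20,Had23,Smi24,BHS25,NY26}. With a constant field, Dong \cite{Don19} proved local well-posedness near the Fermi sea for the planar equation, and global well-posedness in $\R^3$ for trace class data with Coulomb interaction. To our knowledge, no asymptotic stability result is available for \eqref{hartree} at positive density.

The situation is similar for the classical Vlasov equation. Without a field, nonlinear damping in $\R^3$ holds for screened interactions \cite{BMM18,HNR21}; see \cite{Wei24} for the line. For the Coulomb interaction it was first obtained near the Poisson equilibrium \cite{IPWW24}. In a constant field the linearized equation has been analyzed in periodic geometry \cite{BW20,CDRW21}, and a periodic nonlinear model is studied under additional hypotheses in \cite{Ma18}. We know of no global nonlinear damping theorem for a homogeneous magnetized plasma in the whole space.

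The field creates three difficulties.
\begin{enumerate}
\item[(a)] Particles escape only along the field. The potential decays like $1/t$, which is not integrable, and the nonlinearity is quadratic.
\item[(b)] Waves which travel across the field are not damped. These are the Bernstein waves \cite{Ber58}, one branch for each cyclotron harmonic. They rule out the uniform Penrose condition used for screened interactions without a field.
\item[(c)] The transverse drift caused by the potential is a resonant nonlinear effect of size $1/t$. At zero density, resonant transverse dynamics of this type appears for partially confined Schr\"odinger equations \cite{HT16}.
\end{enumerate}

We now describe our stationary solutions. Let $F:[0,\infty)\to[0,1]$ be nonincreasing with $F(E)\lesssim(1+E)^{-5}$. The main examples are the Fermi sea $\mathbf 1_{E\le E_F}$ and the Fermi--Dirac distribution at any temperature. We regard an operator on $L^2(\R^3)$ as a kernel in $(z,z')$ whose values are operators on $L^2(\R^2)$. For $\theta,\nu>0$ set
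\begin{equation}\label{stationary}
 \Gamma_*(z,z')=e^{-\theta|z-z'|}\left(F(h)(z,z')+\nu\,(1+H)^{-5/2}\right).
\end{equation}
Thus $\Gamma_*(z,z')=g(z'-z)$, where $g(\eta)=\sum_ng_n(\eta)\Pi_n$ and
\[
 g_n(\eta)=e^{-\theta|\eta|}\left(g^F_n(\eta)+\nu l_n\right),\qquad
 g_n^F(\eta)=\frac1{2\pi}\int_\R F(n+p^2)e^{-ip\eta}\,dp,\qquad l_n=(1+n)^{-5/2}.
\]
The factor $e^{-\theta|z-z'|}$ convolves the distribution of $p$ with a Lorentzian of width $\theta$. The operator $\Gamma_*$ is nonnegative, commutes with $h$ and has constant finite density, so it solves \eqref{hartree}. We always assume
\begin{equation}\label{condition}
 0<\nu\le c_0\,q^{-1}\min\{1,\mu^2\}\min\{\theta^2,\theta^4\},
\end{equation}
where $c_0$ is an absolute constant fixed in Lemma \ref{energy}. This restricts only $\nu$. For small $\nu$ we have $\|\Gamma_*\|<1$, in agreement with the Pauli principle. As $\theta,\nu\to0$, $\Gamma_*$ converges to $F(h)$ in trace norm per unit volume.

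The perturbation $Q=\Gamma-\Gamma_*$ satisfies
\begin{equation}\label{perturbation}
 i\,\partial_tQ=[h+V,Q]+[V,\Gamma_*],\qquad V=w*\rho_Q,\qquad Q(0)=Q_0 .
\end{equation}
We measure it through the partial Fourier--Wigner transform
\[
 \hat Q(k,\eta)=\int_\R e^{-ikz}\,Q\left(z-\tfrac\eta2,z+\tfrac\eta2\right)dz .
\]

\begin{definition}\label{norms}
Let $W_{nn'}=(n-n')/(l_{n'}-l_n)$ for $n\ne n'$, $W_{nn}=(1+n)^{7/2}$, and $\Lambda=(1+H)^{1/2}$. For operators on $L^2(\R^2)$ put
\[
 \|y\|_X^2=\pi\sum_{n,n'}W_{nn'}\|\Pi_ny\Pi_{n'}\|_{HS}^2,\qquad \|B\|_Y=\max_\pm\|\Lambda^{\pm5/2}B\Lambda^{\mp5/2}\|.
\]
For a continuous $P:\R^2\to X$ which is locally Lipschitz in $\eta$, put
\[
 \|P\|_\lambda=\sup_k\operatorname*{ess\,sup}_\eta\ \omega_\lambda(\eta)\left(\langle k\rangle^3\|P(k,\eta)\|_X+\langle k\rangle^2\|\partial_\eta P(k,\eta)\|_X\right),\qquad \omega_\lambda(\eta)=\langle\eta\rangle^2e^{\lambda|\eta|}.
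\]
An operator is axisymmetric if it commutes with the rotations of the $x$-plane about the origin.
\end{definition}

The exponential weight asks only for localization of the kernel in $z-z'$. In particular $\|\hat Q_0\|_\lambda<\infty$ whenever $Q_0$ has a kernel in $C_c^\infty(\R^3\times\R^3)$. We fix $0<\lambda_0\le\theta/4$. Mild solutions are defined in Section \ref{notation}. Our main result is the following.

\begin{theorem}[Asymptotic Stability]\label{main}
For every $F$ and $\nu$ there is a Lebesgue null set $\mathcal N\subset(0,\infty)^2$ with the following property. If $(q,\mu)\notin\mathcal N$ and \eqref{condition} holds, then there are $\eps_0,C>0$ such that, for every self-adjoint axisymmetric $Q_0$ with $\eps=\|\hat Q_0\|_{\lambda_0}\le\eps_0$, Equation \eqref{perturbation} has a unique global mild solution. It has the following properties.
\begin{enumerate}
\item[(i)] The perturbation decays uniformly in space:
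\[
 \sup_{z,z'}\|Q(t;z,z')\|_X+\|V(t)\|_{L^\infty}\le C\eps(1+t)^{-1+C\eps}.
\]
\item[(ii)] There is a decomposition $V=V^0+V^1$ with
\[
 \|V^0(t)\|_{L^\infty}\le\frac{C\eps}{1+t},\qquad \int_0^\infty\|V^1(t)\|_{L^\infty}\,dt\le C\eps,
\]
and $tV^0(t,x,2tu)$ converges uniformly on $\R^3$ to a function $\Phi(x,u)$ as $t\to\infty$.
\item[(iii)] Let $\Theta(t)=\sum_n\int_1^t\Pi_nV^0(s,x,2sp)\Pi_n\,ds$. It commutes with $h$ and $\Gamma_*$, and has norm at most $C\eps\log t$. There is a unitary operator $\Omega$ such that, strongly as $t\to\infty$,
\[
 e^{i\Theta(t)}e^{ith}\,\Gamma(t)\,e^{-ith}e^{-i\Theta(t)}\longrightarrow\Omega\,\Gamma(0)\,\Omega^* .
\]
\end{enumerate}
\end{theorem}

Without symmetry, and for every interaction, damping holds for an exponentially long time.

\begin{theorem}\label{almost}
Assume \eqref{condition}. There are $\eps_0,c,C>0$ such that, for every self-adjoint $Q_0$ with $0<\eps=\|\hat Q_0\|_{\lambda_0}\le\eps_0$, Equation \eqref{perturbation} has a unique mild solution on $[0,e^{c/\eps}]$, and there
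\[
 \sup_{z,z'}\|Q(t;z,z')\|_X+\|V(t)\|_{L^\infty}\le\frac{C\eps}{1+t}.
\]
\end{theorem}

\begin{remark}\label{sharp}
The rate $1/t$ is optimal. If $Q_0$ is a sufficiently small positive multiple of $|\varphi\rangle\langle\varphi|$, where $0\neq\varphi\in C_c^\infty(\R^3)$ is radial in $x$, then $\Phi\ne0$.
\end{remark}

\begin{remark}
Let $\theta,\nu\to0$ along a sequence satisfying \eqref{condition}. We see that, for almost every $(q,\mu)$, a given Fermi sea or Fermi--Dirac state is a limit of stationary solutions which are asymptotically stable under axisymmetric perturbations. The threshold $\eps_0$ depends on $\theta$ and $\nu$, and we prove nothing about $F(h)$ itself. Like the Poisson equilibrium of \cite{IPWW24}, the state $\Gamma_*$ has infinite kinetic energy per unit volume.
\end{remark}

As in \cite{IPWW24}, a Lorentzian tail damps a wave of longitudinal frequency $k$ at a rate proportional to $|k|$. For the Bernstein waves this gives only the non-integrable decay $1/t$. The missing gain must come from their motion across the field. This motion is governed by the planar equation of \cite{Don19}, linearized at $g(0)$:
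\begin{equation}\label{planar}
 i\,\partial_ty=\cL y:=[H,y]+[w_0*\rho_y,g(0)],\qquad w_0(x)=\int_\R w(x,z)\,dz .
\end{equation}
The flow of $H$ is periodic, so any decay in \eqref{planar} is produced by the interaction.

\begin{theorem}[Local Decay Estimate]\label{decay}
Let $\sigma=1/4000$. For every $F$ and $\nu$ there is a null set $\mathcal N\subset(0,\infty)^2$ such that, for $(q,\mu)\notin\mathcal N$, all axisymmetric $y\in X$ and all $L\ge1$,
\[
 \frac1L\int_0^L\left\|w_0*\rho_{e^{-it\cL}y}-V^0[y]\right\|_Ydt\lesssim L^{-\sigma}\|y\|_X .
\]
Here $V^0[y]$ is the static potential defined in \eqref{static}.
\end{theorem}

A proof by stationary phase would need nondegeneracy of infinitely many dispersion curves, with uniform constants. We use instead a pair counting argument in the parameters $(q,\mu)$, modelled on Kaufman's proof of the projection theorem \cite{Kau68}.

Two more ingredients are needed. The first is a bound for the linearized flow with no loss of derivatives, weights or powers of time. It comes from the second variation of the free energy, a classical tool, which also dictates the weights $W_{nn'}$. The second is a normal form for the quadratic term on the diagonal blocks of the Landau decomposition. One resonant term vanishes by axisymmetry, and another cancels when the two interacting frequencies are exchanged. High frequencies are absorbed by letting $\lambda$ decrease in time, as is usual in Landau damping \cite{MV11,GNR21}.

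Section \ref{notation} fixes notation and rewrites the equation. Section \ref{properties} collects facts about $H$ and the spaces $X$ and $Y$. In Section \ref{linear} we prove the linear estimates, including Theorem \ref{decay}. In Section \ref{stability} we prove Theorems \ref{almost} and \ref{main}. Section \ref{conclusion} lists what remains open.

\section{Notation}\label{notation}

We write $\N=\{0,1,\dots\}$ and $\langle a\rangle=(1+|a|^2)^{1/2}$. Implicit constants may depend on $F,\theta,\nu,q,\mu,\lambda_0$, but not on time, the frequencies, the size of the data or $\lambda\in[\lambda_0/2,\lambda_0]$. We abbreviate $\omega=\omega_\lambda$. We will often use
\begin{equation}\label{weight}
 \omega(\eta+\eta')\le2\omega(\eta)\omega(\eta'),\qquad \omega(\eta)\lesssim e^{\theta|\eta|/3},\qquad
 \frac{e^{-\theta|\eta-\eta'|/2}}{\omega(\eta')}\lesssim\frac{e^{-\theta|\eta-\eta'|/6}}{\omega(\eta)} .
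\end{equation}
On $\R^2$ we set $\hat V(\xi)=\int e^{-i\xi\cdot x}V\,dx$, and on $\R^3$ we set $V_k(x)=\int e^{-ikz}V\,dz$. Whenever two Landau indices $n,n'$ occur, $m$ stands for $n-n'$. For an operator $B$ on $L^2(\R^2)$,
\[
 B^t=e^{itH}Be^{-itH},\qquad \E B=\sum_n\Pi_nB\Pi_n=\frac1{2\pi}\int_0^{2\pi}B^s\,ds .
\]
Neither operation increases the norms of $X$ and $Y$.

The profile of $Q$ is $P(t,k,\eta)=\hat Q(t,k,\eta-2kt)^t$. The potential is recovered from it by
\begin{equation}\label{ydef}
 y(t,k)=\hat Q(t,k,0)=P(t,k,2kt)^{-t},\qquad V_k(t)=w_k*\rho_{y(t,k)} .
\end{equation}
Put $\eta_t=\eta-2kt$. The transform of $[p^2,Q]$ is $2ik\partial_\eta\hat Q$, so Equation \eqref{perturbation} becomes
\begin{equation}\label{profile}
 i\,\partial_tP=e^{-ik\eta_t/2}V_k^t\,g(\eta_t)-e^{ik\eta_t/2}g(\eta_t)V_k^t+N,
\end{equation}
where $N=N_t(V,P)$ is given by
\begin{equation}\label{Ndef}
 N_t(V,P)(k,\eta)=\frac1{2\pi}\int_\R\left(e^{-i\ell\eta_t/2}V_\ell^tP(k-\ell,\eta-2\ell t)-e^{i\ell\eta_t/2}P(k-\ell,\eta-2\ell t)V_\ell^t\right)d\ell .
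\end{equation}
A mild solution is a $P$ which is continuous in $(t,k,\eta)$ with values in $X$, has $\|P(t)\|_{\lambda_0/2}$ locally bounded, and satisfies the time integrated form of \eqref{profile}.

\section{Properties of $H$}\label{properties}

Separating the cyclotron motion from the guiding center identifies $L^2(\R^2)$ with $\ell^2(\N)\otimes L^2(\R)$. Then $H$ is the number operator of the first factor, and $e^{i\xi\cdot x}=D(\xi)\otimes D'(\xi)$ is a product of Weyl operators; see \cite[Chapter 1]{Fol89} and \cite[Section 3]{Don19}. The moduli $|D_{nn'}(\xi)|$ of the matrix elements are radial in $\xi$ and symmetric in $n,n'$. The identity $e^{-i\xi\cdot x}He^{i\xi\cdot x}=H+2\xi\cdot(-i\nabla-\mathbf A)+|\xi|^2$ shows that
\begin{equation}\label{moments}
 n'\mapsto|D_{nn'}(\xi)|^2\ \text{ is a probability distribution with mean } n+|\xi|^2\text{ and variance }(2n+1)|\xi|^2 .
\end{equation}

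We represent an operator $y$ by the functions $y_{nn'}(\xi)=\Tr\left((|n'\rangle\langle n|\otimes D'(\xi)^*)\,y\right)$. Write $|y|_W^2=\sum W_{nn'}|y_{nn'}|^2$. By Moyal's identity, this representation identifies $X$ isometrically with $L^2(d\xi;\ell^2_W)$. The density of $y$ and the operator of multiplication by $V$ are given by
\begin{equation}\label{dictionary}
 \hat\rho_y(\xi)=\rho(y):=\sum_{n,n'}\overline{D_{nn'}(\xi)}\,y_{nn'}(\xi),\qquad V_{nn'}(\xi)=\frac1{4\pi}\hat V(\xi)D_{nn'}(\xi).
\end{equation}
Accordingly we put $\alpha=\hat w(\xi,k)/4\pi$ and $\alpha_0=\hat w(\xi,0)/4\pi$. Since $1-r^{5/2}\sim1-r$ on $[0,1]$,
\begin{equation}\label{Wsize}
 W_{nn'}\sim(1+\min\{n,n'\})^{5/2}(1+\max\{n,n'\}).
\end{equation}

\begin{lemma}\label{sums}
With absolute constants,
\[
 \sum_{n,n'}\frac{|D_{nn'}|^2}{W_{nn'}}\lesssim\langle\xi\rangle^{-2},\qquad
 \sum_{n,n'}\frac{m^2|D_{nn'}|^2}{W_{nn'}}\le\sum_{n,n'}W_{nn'}(l_n+l_{n'})^2|D_{nn'}|^2\lesssim\langle\xi\rangle^2 .
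\]
In particular $\|\rho_y\|_{H^1}+\|w_k*\rho_y\|_{H^3}\lesssim\|y\|_X$ and $\|(w_k-w_0)*\rho_y\|_{H^3}\lesssim|k|\|y\|_X$.
\end{lemma}
\begin{proof}
By symmetry we may sum over $n\le n'$. The first sum is then $\lesssim\sum_nl_n\sum_{n'\ge n}|D_{nn'}|^2/(1+n')$, which is bounded. Let $|\xi|\ge1$. By \eqref{moments} and Chebyshev's inequality, the indices $n'\le|\xi|^2/2$ have probability at most $4(2n+1)|\xi|^{-2}$. Using $1+n'\ge1+n$ for these, we see that the inner sum is $\lesssim|\xi|^{-2}$.

The middle inequality follows from $m=W_{nn'}(l_{n'}-l_n)$. By \eqref{moments} and \eqref{Wsize}, the last sum is $\lesssim\sum_nl_n(1+n+|\xi|^2)$. The bounds on $\rho_y$ follow by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{module}
We have $\|By\|_X+\|yB\|_X\lesssim\|B\|_Y\|y\|_X$. For functions on $\R^2$,
\[
 \|V\|_{L^\infty}\le\|V\|_Y\lesssim\min\left\{\|V\|_{H^2}^{1/2}\|V\|_{H^3}^{1/2},\ \|V\|_{W^{3,\infty}}\right\}.
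\]
\end{lemma}
\begin{proof}
By interpolation, $\|\Lambda^sB\Lambda^{-s}\|\le\|B\|_Y$ for $|s|\le5/2$. By \eqref{Wsize}, $\|y\|_X$ is equivalent to the infimum of $\|\Lambda^{5/2}y_1\Lambda\|_{HS}+\|\Lambda y_2\Lambda^{5/2}\|_{HS}$ over $y=y_1+y_2$. This gives the first claim and the lower bound for $\|V\|_Y$.

For integer $j$, $\|\Lambda^ju\|_{L^2}$ is equivalent to the sum of the $L^2$ norms of the covariant derivatives of $u$ of order at most $j$. The diamagnetic inequality gives $\|u\|_{L^4}\lesssim\|\Lambda u\|_{L^2}$, and $\Pi_n(x,x)=1/4\pi$ gives $\|u\|_{L^\infty}\lesssim\|\Lambda^2u\|_{L^2}$. By the Leibniz rule, $\|\Lambda^jV\Lambda^{-j}\|\lesssim\min\{\|V\|_{H^j},\|V\|_{W^{j,\infty}}\}$ for $j=2,3$. Interpolate and take adjoints.
\end{proof}

\begin{lemma}\label{commute}
If $B$ and $y$ are bounded and axisymmetric, then $\E[\E B,y]=[\E B,\E y]=0$.
\end{lemma}
\begin{proof}
The first equality holds because $\E B$ commutes with every $\Pi_n$. Both $\E B$ and $\E y$ commute with $H$ and with the angular momentum. The joint eigenspaces of these two operators are one dimensional and span $L^2(\R^2)$. Hence $\E B$ and $\E y$ are diagonal in the same basis.
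\end{proof}

We end with some bounds for the stationary solution. The decay of $F$ gives $|\partial_\eta^jg_n^F|\lesssim(1+n)^{-7/2}$ for $j\le2$, whereas $|l_n-l_{n'}|\gtrsim(1+\min\{n,n'\})^{-7/2}$ for $n\ne n'$. Therefore, for $\eta\ne0$,
\begin{equation}\label{psi}
 |g_n|+|g_n'|\lesssim l_ne^{-\theta|\eta|},\qquad g_{n'}-g_n=(l_{n'}-l_n)\psi_{nn'},\qquad \sum_{j\le2}|\partial_\eta^j\psi_{nn'}|\lesssim e^{-\theta|\eta|},
\end{equation}
where we set $\psi_{nn}=\nu e^{-\theta|\eta|}$. Each $\psi_{nn'}$ is continuous, and $\psi_{nn'}(0)\ge\nu$ because $F$ is nonincreasing. The linear term in \eqref{profile} involves
\begin{equation}\label{Gdef}
 G_{nn'}(\eta)=e^{-ik\eta/2}g_{n'}(\eta)-e^{ik\eta/2}g_n(\eta)=(l_{n'}-l_n)\psi_{nn'}(\eta)+\tilde G_{nn'}(\eta).
\end{equation}
The remainder defined by this equation satisfies
\begin{equation}\label{Gtilde}
 |\tilde G_{nn'}|+|\tilde G_{nn'}'|\lesssim|k|(l_n+l_{n'})e^{-3\theta|\eta|/4}.
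\end{equation}

\section{Energy and Local Decay Estimates}\label{linear}

We start with the Volterra equation for the density at fixed $\xi$ and $k\ne0$. Put $\kappa=2\theta|k|$. Let $\cJ$ be either $\N^2$ or its diagonal, and set
\[
 K_\cJ(t)=-i\sum_\cJ|D_{nn'}|^2e^{-imt}G_{nn'}(2kt).
\]

\begin{lemma}\label{energy}
Assume \eqref{condition} and let $0<\alpha'\le\alpha$. Let $S:[t_0,t_1]\to\ell^2_W(\cJ)$ be absolutely continuous, and let $\rho$ solve
\begin{equation}\label{volterra}
 \rho(t)=\sum_\cJ\overline{D_{nn'}}e^{-imt}S_{nn'}(t)+\alpha'\int_{t_0}^tK_\cJ(t-s)\rho(s)\,ds .
\end{equation}
Define
\[
 \mathsf s=|\dot S|_W+|k||S|_W,\qquad \cI(t)=e^{-\kappa(t-t_0)/2}|S(t_0)|_W+\int_{t_0}^te^{-\kappa(t-s)/2}\mathsf s(s)\,ds .
\]
Then $\sqrt{\alpha'}\,|\rho|\lesssim\cI$. Moreover there are $u,\tilde u$ such that
\begin{equation}\label{derivative}
 -i\alpha'\rho\,e^{imt}(l_{n'}-l_n)D_{nn'}=\dot u_{nn'}+\tilde u_{nn'},\qquad |u|_W\lesssim\cI,\qquad|\tilde u|_W\lesssim\mathsf s+|k|\cI .
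\end{equation}
\end{lemma}
\begin{proof}
We have $e^{\theta|\eta|}G_{nn'}=G^F_{nn'}+\nu(l_{n'}-l_n)+\nu r_{nn'}$, where
\begin{align*}
 G^F_{nn'}(\eta)&=\frac1{2\pi}\int_\R\left(F\big(n'+(p-\tfrac k2)^2\big)-F\big(n+(p+\tfrac k2)^2\big)\right)e^{-ip\eta}\,dp,\\
 r_{nn'}(\eta)&=l_{n'}(e^{-ik\eta/2}-1)-l_n(e^{ik\eta/2}-1).
\end{align*}
The second argument of $F$ exceeds the first by $m+2kp$. As $F$ is nonincreasing,
\[
 \sum_\cJ|D_{nn'}|^2e^{-imt}G^F_{nn'}(2kt)=\int_\R e^{-iEt}\,d\varsigma(E),\qquad E\,d\varsigma(E)\ge0 .
\]
The real measure $\varsigma$ satisfies $\int\langle E\rangle\,d|\varsigma|<\infty$, by \eqref{moments}. Put $v=\alpha'e^{\kappa t}\rho$ and
\begin{align*}
 \phi(t,E)&=-i\int_{t_0}^te^{-iE(t-s)}v(s)\,ds,\\
 a_{nn'}(t)&=e^{(\kappa-im)t}S_{nn'}(t)-i\nu D_{nn'}\int_{t_0}^te^{-im(t-s)}\big(l_{n'}-l_n+r_{nn'}(2k(t-s))\big)v(s)\,ds .
\end{align*}
Equation \eqref{volterra} now reads $v/\alpha'=\rho(a)+\int\phi\,d\varsigma$. Since $r_{nn'}(0)=0$,
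\begin{equation}\label{system}
 \dot\phi=-iE\phi-iv,\qquad \dot a_{nn'}=-ima_{nn'}-i\nu(l_{n'}-l_n)D_{nn'}v+f_{nn'},
\end{equation}
where
\[
 f_{nn'}=e^{-imt}\partial_t(e^{\kappa t}S_{nn'})-2ik\nu D_{nn'}\int_{t_0}^te^{-im(t-s)}r_{nn'}'(2k(t-s))v(s)\,ds .
\]

Consider the energy
\[
 \cE=\nu^{-1}|a|_W^2+\int|\phi|^2E\,d\varsigma+|v|^2/\alpha' .
\]
It is absolutely continuous, because $e^{imt}a$ is absolutely continuous in $\ell^2_W$ and $\sum m^2|D_{nn'}|^2/W_{nn'}<\infty$. Using $W_{nn'}(l_{n'}-l_n)=m$, we find that the derivatives of its three terms are
\begin{gather*}
 2\re\Big(i\bar v\,\rho(ma)+\nu^{-1}\langle a,f\rangle_W\Big),\qquad 2\re\Big(i\bar v\int E\phi\,d\varsigma\Big),\\
 2\re\Big(-i\bar v\,\rho(ma)-i\bar v\int E\phi\,d\varsigma+\bar v\rho(f)\Big).
\end{gather*}
In the third we dropped imaginary multiples of $|v|^2$. Only the terms containing $f$ survive in the sum.

Let $\alpha_*=q/\min\{1,\mu^2\}$, so that $\alpha'\langle\xi\rangle^2\le\alpha_*$. We have $|v|\le\sqrt{\alpha'\cE}$ and $|r_{nn'}'|\le|k|(l_n+l_{n'})$. Lemma \ref{sums} gives, with an absolute constant $C_1$,
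\begin{equation}\label{fbound}
 \frac d{dt}\sqrt\cE\le\left(\nu^{-1/2}+C_1\sqrt{\alpha_*}\right)|f|_W,\qquad
 |f|_W\le Ce^{\kappa t}\mathsf s+C_1\nu\sqrt{\alpha_*}\,k^2\int_{t_0}^t\sqrt\cE\,ds .
\end{equation}
Choose $c_0$ in \eqref{condition} so that $C_1\sqrt{\nu\alpha_*}+C_1^2\nu\alpha_*\le\theta^2$. Then $Z=\sqrt\cE+\frac\kappa2\int_{t_0}^t\sqrt\cE$ satisfies $\dot Z\le\frac\kappa2Z+Ce^{\kappa t}\mathsf s$. Since $Z(t_0)\lesssim e^{\kappa t_0}|S(t_0)|_W$, we obtain $e^{-\kappa t}Z\lesssim\cI$. This proves the bound for $\rho$.

Finally take $u=\nu^{-1}e^{(im-\kappa)t}a$ and $\tilde u=\kappa u-\nu^{-1}e^{(im-\kappa)t}f$. Then \eqref{derivative} follows from \eqref{system}, \eqref{fbound} and the bound for $Z$.
\end{proof}

\begin{proposition}\label{linearbound}
Assume \eqref{condition}, and let $N$ be a given continuous function with $\|N(t)\|_\lambda$ bounded on $[t_0,t_1]$. Then the linear problem \eqref{ydef}, \eqref{profile} has a unique solution with given $P(t_0)$, and for some constant $C_0\ge1$,
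\[
 \sup_{[t_0,t_1]}\|P(t)\|_\lambda\le C_0M,\qquad M=\|P(t_0)\|_\lambda+\int_{t_0}^{t_1}\|N(s)\|_\lambda\,ds .
\]
\end{proposition}
\begin{proof}
Write $P=P^{\rm s}+P^{\rm r}$, where the source and the response are
\begin{equation}\label{response}
 P^{\rm s}(t)=P(t_0)-i\int_{t_0}^tN\,ds,\qquad
 P^{\rm r}_{nn'}(t,k,\eta)=-i\int_{t_0}^t\alpha\rho(s)e^{ims}D_{nn'}G_{nn'}(\eta-2ks)\,ds,
\end{equation}
and $\rho(s)=\rho(y(s,k))$. Clearly $\|P^{\rm s}\|_\lambda\le M$. Lemma \ref{sums} and \eqref{psi} give
\begin{equation}\label{crude}
 \|P^{\rm r}(t,k,\eta)\|_X+\langle k\rangle^{-1}\|\partial_\eta P^{\rm r}(t,k,\eta)\|_X\lesssim\int_{t_0}^te^{-\theta|\eta-2ks|}\|y(s,k)\|_X\,ds .
\end{equation}
Setting $\eta=2kt$ in \eqref{response}, we get a Volterra equation for $y(\cdot,k)$ in $X$ with bounded kernel. Iteration yields existence, uniqueness and continuity in all variables.

If $|k|\ge k_0$ with $k_0$ large, then by \eqref{weight} and \eqref{crude} the Volterra operator has norm at most $1/2$ for the norm $\sup_t\omega(2kt)\|y\|_X$. Thus $\omega(2kt)\|y\|_X\le2M\langle k\rangle^{-3}$, and \eqref{crude} gives the desired bound for these $k$.

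Let $0<|k|\le k_0$; the case $k=0$ follows by continuity. For almost every $\xi$, $\rho$ solves \eqref{volterra} with $\cJ=\N^2$, $\alpha'=\alpha$ and $S(t)=P^{\rm s}(t,k,2kt)$. The chain rule and \eqref{weight} give
\begin{equation}\label{sI}
 \omega(2kt)\|\mathsf s(t)\|_{L^2_\xi}\lesssim\|N(t)\|_\lambda+|k|M,\qquad \omega(2kt)\|\cI(t)\|_{L^2_\xi}\lesssim M .
\end{equation}
Insert \eqref{Gdef} into \eqref{response}. For the part with $\tilde G$ we use \eqref{Gtilde}, Lemma \ref{sums} and $\langle\xi\rangle\alpha|\rho|\lesssim\cI$. By \eqref{derivative}, the other part and its $\eta$-derivative equal
\[
 \int_{t_0}^t(\dot u_{nn'}+\tilde u_{nn'})(s)\,\partial_\eta^j\psi_{nn'}(\eta-2ks)\,ds,\qquad j=0,1 .
\]
We integrate $\dot u$ by parts. Boundary terms appear at $t_0$ and $t$, and also at $\eta/2k$ if this point lies in $(t_0,t)$, because $\psi'_{nn'}$ jumps at the origin. Denoting these points by $s_i$, we obtain
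\[
 |P^{\rm r}|_W+|\partial_\eta P^{\rm r}|_W\lesssim\sum_ie^{-\theta|\eta-2ks_i|/2}\cI(s_i)+\int_{t_0}^te^{-\theta|\eta-2ks|/2}(\mathsf s+|k|\cI)\,ds .
\]
By \eqref{sI} and \eqref{weight}, the $L^2_\xi$ norm of the right side is $\lesssim M/\omega(\eta)$.
\end{proof}

We turn to the planar equation \eqref{planar}. Let $\tilde W_{nn'}=W_{nn'}/\psi_{nn'}(0)\sim W_{nn'}$ and $d_{nn'}=D_{nn'}/\tilde W_{nn'}$. At fixed $\xi$,
\begin{equation}\label{Lformula}
 (\cL y)_{nn'}=m\big(y_{nn'}+\alpha_0\rho(y)d_{nn'}\big).
\end{equation}
This is a bounded perturbation of multiplication by $m$. It is self-adjoint for the inner product
\[
 (y,y')=\sum\tilde W_{nn'}\overline{y_{nn'}}y'_{nn'}+\alpha_0\overline{\rho(y)}\rho(y'),
\]
which is equivalent to that of $\ell^2_W$ uniformly in $\xi$. Hence $e^{-it\cL}$ is uniformly bounded on $X$. It conserves $\E y$ and preserves axisymmetry. Put
\[
 \chi(\zeta)=\sum_{n\ne n'}\frac{|D_{nn'}|^2}{\tilde W_{nn'}}\frac m{m-\zeta}=\sum_{n>n'}\frac{|D_{nn'}|^2}{\tilde W_{nn'}}\frac{2m^2}{m^2-\zeta^2},\qquad \fd(\xi)=1+\alpha_0\chi(0)\ge1 .
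\]
Note that $\chi$ does not depend on $q$, $\mu$ or $\theta$.

The projection $y^0$ of $y$ onto $\ker\cL$ is the long time average of $e^{-it\cL}y$, so $\E y^0=\E y$. By \eqref{Lformula}, $y^0_{nn'}=-\alpha_0\rho(y^0)d_{nn'}$ for $n\ne n'$. Therefore $\rho(y^0)=\rho(\E y)/\fd$. We let $V^0[y]$ be the potential of $y^0$:
\begin{equation}\label{static}
 \widehat{V^0[y]}(\xi)=\frac{\hat w(\xi,0)}{\fd(\xi)}\,\rho(\E y),\qquad \|V^0[y]\|_{H^3}\lesssim\|\E y\|_X .
\end{equation}

\begin{proof}[Proof of Theorem \ref{decay}]
1. The spectral measure of the density.

Let $\chi_*=\rho(d)\lesssim1$ and $\mathsf e=d/(1+\alpha_0\chi_*)$. Then $\rho(y)=(\mathsf e,y)$ and $\cL\mathsf e=md$. By Lemma \ref{sums}, $(\mathsf e,\mathsf e)\lesssim1$ and $(\cL\mathsf e,\cL\mathsf e)\lesssim\langle\xi\rangle^2$. The equation $(\cL-\zeta)y=d$ means $y=(1-\alpha_0m\rho(y))d/(m-\zeta)$, which gives $(1+\alpha_0\chi(\zeta))\rho(y)=(\chi(\zeta)-\chi_*)/\zeta$. Hence
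\begin{equation}\label{borel}
 (\mathsf e,(\cL-\zeta)^{-1}\mathsf e)=\frac1{\alpha_0\zeta}\left(\frac1{1+\alpha_0\chi_*}-\frac1{1+\alpha_0\chi(\zeta)}\right).
\end{equation}
Let $\fm_\xi$ be the spectral measure of $\mathsf e$ with its atom at $0$ removed. Since $\chi\ge0$ on $(-1,1)$, Equation \eqref{borel} shows that $\fm_\xi$ is supported in $\{|E|\ge1\}$.

It suffices to treat $L=2,4,8,\dots$ Put $R=L^{1/2000}$. We claim that, for almost every $(q,\mu)$,
\begin{equation}\label{holder}
 \int_{|\xi|\le R}\fm_\xi(I)\,d\xi\lesssim R^6L^{-1/32}\quad\text{for all such $L$ and all intervals $I$ of length }1/L .
\end{equation}

2. Proof of the claim.

Write $\alpha_0^{-1}=c_1|\xi|^2+c_2$. The map $(q,\mu)\mapsto(c_1,c_2)$ is a diffeomorphism of $(0,\infty)^2$. For integers $j$ with $L/2\le|j|\le L^{5/4}$, let $\zeta_j=(j+i)/L$ and
\[
 \Sigma_j=\left\{|\xi|\le R:\ \big|c_1|\xi|^2+c_2+\re\chi(\zeta_j,\xi)\big|\le L^{-3/4}\right\}.
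\]
Call a pair $(\xi,\xi')$ separated if $\big||\xi|^2-|\xi'|^2\big|>L^{-1/8}$. The parameters $(c_1,c_2)$ for which a given separated pair lies in $\Sigma_j^2$ belong to a parallelogram of area at most $4L^{-3/2+1/8}$. Let $A_L$ be the sum over $j$ of the measures of the sets of separated pairs in $\Sigma_j^2$. By Fubini's theorem,
\[
 \iint A_L\,dc_1dc_2\lesssim L^{5/4}R^4L^{-3/2+1/8}=R^4L^{-1/8}.
\]
Thus $\sum_LL^{1/16}R^{-4}A_L<\infty$ outside a null set, which we take as $\mathcal N$. The pairs in the disc which are not separated have measure $\lesssim R^2L^{-1/8}$. So, outside $\mathcal N$, we have $|\Sigma_j|\lesssim R^2L^{-1/32}$ for all $j$ and $L$.

An interval of length $1/L$ which meets $\{|E|\ge1\}$ lies in some $I_j=[\frac{j-1}L,\frac{j+1}L]$ with $|j|\ge L/2$. If $|j|>L^{5/4}$, the bound on $\cL\mathsf e$ gives $\fm_\xi(I_j)\lesssim R^2L^{-1/2}$. Otherwise we use $\fm_\xi(I_j)\lesssim1$ for $\xi\in\Sigma_j$. For the remaining $|\xi|\le R$, Equation \eqref{borel} gives
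\[
 \fm_\xi(I_j)\le\frac2L\left|(\mathsf e,(\cL-\zeta_j)^{-1}\mathsf e)\right|\lesssim R^4L^{-1/4}.
\]
This proves \eqref{holder}.

3. Decay of the potential.

Let $\|y\|_X=1$ and $U(t)=w_0*\rho_{e^{-it\cL}y}-V^0[y]$. This function is radial and bounded in $H^3$. Split it as $U_{\le}+U_>$ according to $|\xi|\le R$ or $|\xi|>R$. By Lemma \ref{module} and Bernstein's inequality,
\[
 \|U_>\|_Y\lesssim R^{-1/2},\qquad\|U_\le\|_Y\lesssim R^3\|U_\le\|_{L^\infty}.
\]

For fixed $x$, $U_\le(t,x)$ is the inner product, in the direct integral over $\xi$, of $e^{-it\cL}y$ with a vector whose spectral measure satisfies $\fm\lesssim\int_{|\xi|\le R}\fm_\xi\,d\xi$. Hence $U_\le(t,x)=\int e^{-itE}\varphi(E)\,d\fm(E)$ with $\|\varphi\|_{L^2(\fm)}\lesssim1$. As in \cite{Str90,Las96}, we majorize $\mathbf 1_{[0,L]}$ by a Gaussian and apply Schur's test with \eqref{holder}:
\[
 \frac1L\int_0^L|U_\le(t,x)|^2dt\lesssim\iint e^{-L^2(E-E')^2/4}|\varphi(E)||\varphi(E')|\,d\fm\,d\fm\lesssim R^6L^{-1/32}.
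\]

We also have $|\nabla U_\le|\lesssim1$, and $|U_\le(t,x)|\lesssim|x|^{-1/2}$ by the radial Sobolev inequality. With $x_j=(jR^{-4},0)$ it follows that
\[
 \|U_\le(t)\|_{L^\infty}\lesssim R^{-4}+\sum_{0\le j\le R^{12}}|U_\le(t,x_j)| .
\]
The mean of $\|U\|_Y$ over $[0,L]$ is therefore $\lesssim R^{-1/2}+R^{18}L^{-1/64}\lesssim L^{-1/4000}$.
\end{proof}

\section{Asymptotic Stability of the System}\label{stability}

\begin{lemma}\label{bilinear}
For any family $V_\ell\in Y$, let $\cV(\ell)=\omega(2\ell t)\langle\ell\rangle^3\|V_\ell\|_Y$. Then
\[
 \|N_t(V,P)\|_\lambda\lesssim\min\left\{(1+t)^{-1}\|\cV\|_{L^\infty},\ \|\cV\|_{L^1}\right\}\|P\|_\lambda .
\]
If $V$ is given by \eqref{ydef}, then $\|\cV\|_{L^\infty}\lesssim\|P(t)\|_\lambda$.
\end{lemma}
\begin{proof}
In \eqref{Ndef}, the derivative $\partial_\eta$ either falls on $P$ or produces a factor $\ell/2$. By Lemma \ref{module}, the weighted integrand is at most a constant times
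\[
 \cV(\ell)\|P\|_\lambda\left(\langle2\ell t\rangle^{-2}+\langle\eta-2\ell t\rangle^{-2}\right)\left(\langle\ell\rangle^{-2}+\langle k-\ell\rangle^{-2}\right).
\]
The product of the two brackets is bounded, and its integral in $\ell$ is $\lesssim(1+t)^{-1}$. The last statement follows from Lemmas \ref{sums} and \ref{module}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almost}]
By Proposition \ref{linearbound}, Lemma \ref{bilinear} and the contraction mapping principle, there is $c>0$ such that
\begin{equation}\label{local}
 \|P(t_0)\|_\lambda\le M,\quad M\log\frac{1+t_1}{1+t_0}\le c\quad\Longrightarrow\quad P\text{ exists on }[t_0,t_1]\text{ and }\|P(t)\|_\lambda\le2C_0M .
\end{equation}
The same estimates give uniqueness, and hence the propagation of self-adjointness and of axisymmetry. We have $\|\hat Q(t,k,\eta)\|_X\le\langle k\rangle^{-3}\omega(\eta+2kt)^{-1}\|P(t)\|_\lambda$. Fourier inversion in $k$ yields
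\begin{equation}\label{physical}
 \sup_{z,z'}\|Q(t;z,z')\|_X+\|V(t)\|_{L^\infty}\lesssim(1+t)^{-1}\|P(t)\|_\lambda .
\end{equation}
Take $t_0=0$, $\lambda=\lambda_0$ and $M=\eps$ in \eqref{local}.
\end{proof}

For the global result we set
\[
 \delta=\frac\sigma{20},\qquad\lambda(t)=\frac{\lambda_0}2\left(1+(1+t)^{-\delta}\right),\qquad V^0_k(t)=V^0[y(t,k)],\qquad V^1_k=V_k-V^0_k .
\]

\begin{proposition}\label{bootstrap}
Assume \eqref{condition} and $(q,\mu)\notin\mathcal N$. Let $P$ be an axisymmetric mild solution with $\eps=\|P(0)\|_{\lambda_0}\le\eps_1\le1$ and
\begin{equation}\label{hypothesis}
 \|P(t)\|_{\lambda(t)}\le\eps_1(1+t)^\delta,\qquad0\le t\le t_* .
\end{equation}
Then $\|P(t_*)\|_{\lambda(t_*)}\le C_0\eps(2+t_*)^{C\eps_1}$.
\end{proposition}
\begin{proof}
Fix $\lambda=\lambda(t_*)$ and $\omega=\omega_\lambda$. For $T=1,2,4,\dots$ put
\[
 J_T=[T,2T]\cap[0,t_*],\qquad r_T=T^{-1+4\delta}.
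\]
Lemma \ref{bilinear} gives $\|N(t)\|_{\lambda(t)}\lesssim\eps_1^2(1+t)^{2\delta-1}$. We differentiate \eqref{ydef}, use \eqref{profile} at $\eta_t=0$, and replace $w_k$ by $w_0$ with the help of Lemma \ref{sums}. This shows that $y(t,k)$ is a mild solution of
\begin{equation}\label{almostplanar}
 i\,\partial_ty=\cL y+f,\qquad\omega(2kt)\|f(t,k)\|_X\lesssim\eps_1|k|(1+t)^\delta+\eps_1(1+t)^{2\delta-1}.
\end{equation}
Since $\E\cL=0$, we have $\|\partial_tV^0_k\|_{H^3}\lesssim\|f\|_X$. So, for $t\in J_T$ and $|\ell|\le2r_T$,
\begin{equation}\label{slow}
 \omega(2\ell t)\|V^0_\ell\|_{H^3}\lesssim\eps_1T^\delta,\qquad\omega(2\ell t)\left(\|\partial_tV^0_\ell\|_{H^3}+\|f(t,\ell)\|_X\right)\lesssim\eps_1T^{-1+5\delta}.
\end{equation}

1. High frequencies.

Let $\vartheta(t)=\exp(-(\lambda(t)-\lambda)T^{4\delta})$ on $J_T$. Since $\lambda(t)-\lambda\gtrsim T^{-1-\delta}(\max J_T-t)$,
\begin{equation}\label{high}
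 \omega(\eta)\le\vartheta(t)\,\omega_{\lambda(t)}(\eta)\quad\text{for }|\eta|\ge T^{4\delta},\qquad\int_{J_T}\vartheta\,dt\lesssim T^{1-3\delta}.
\end{equation}
In particular $\cV(\ell)\lesssim\eps_1T^\delta\vartheta(t)$ for $t\in J_T$ and $|\ell|\ge r_T/2$.

\smallskip
2. The Bernstein waves are integrable.

Let $|\ell|\le2r_T$, and cut $J_T$ into $O(\sqrt T)$ intervals of length at most $L=\sqrt T$. On each of them $\omega(2\ell t)$ varies by a bounded factor. If $t_j$ is the left endpoint, then \eqref{almostplanar} and \eqref{slow} give
\[
 \omega(2\ell t)\left\|y(t,\ell)-e^{-i(t-t_j)\cL}y(t_j,\ell)\right\|_X\lesssim\eps_1T^{-1/2+5\delta}.
\]
The error from replacing $w_\ell$ by $w_0$ is smaller still. By Theorem \ref{decay},
\[
 \int_{J_T}\omega(2\ell t)\|V^1_\ell\|_Y\,dt\lesssim\eps_1T\left(T^{\delta-\sigma/2}+T^{-1/2+5\delta}\right)\lesssim\eps_1T^{1-9\delta}.
\]
Integrating in $\ell$, we obtain
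\begin{equation}\label{fast}
 \int_{J_T}\int_{|\ell|\le2r_T}\omega(2\ell t)\|V^1_\ell\|_Y\,d\ell\,dt\lesssim\eps_1T^{-5\delta}.
\end{equation}

3. Cancellation on the diagonal blocks.

We claim that
\begin{equation}\label{null}
 \omega(\eta)\left\|\int_T^{t'}\E N(t,k,\eta)\,dt\right\|_X\lesssim\eps_1^2T^{-\delta},\qquad t'\in J_T,\quad|k|\le r_T,\quad\eta\in\R .
\end{equation}
For $|\eta|\ge T^{4\delta}$ this follows from \eqref{high} and the bound for $\|N(t)\|_{\lambda(t)}$. Let $|\eta|\le T^{4\delta}$, and set
\[
 I=\{\ell:|\ell-k/2|\le r_T\},\qquad\ell'=k-\ell .
\]
The interval $I$ is invariant under $\ell\mapsto\ell'$. On $I$ we have $|\ell|,|\ell'|\le2r_T$, and outside $I$ we have $|\ell|\ge r_T/2$.

We make three changes in \eqref{Ndef} and record their costs in the left side of \eqref{null}. Restricting $\ell$ to $I$ costs $\eps_1^2T^{-\delta}$, by Step 1 and Lemma \ref{bilinear}. On $I$ we have $|\ell\eta_t|\lesssim T^{-1+8\delta}$, so replacing the two phases by $1$ costs $\eps_1^2T^{-1+14\delta}$. Replacing $V_\ell$ by $V^0_\ell$ costs $\eps_1^2T^{-4\delta}$, by \eqref{fast}. By Lemma \ref{commute} we may then subtract $\E V^0_\ell$. It remains to estimate
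\begin{equation}\label{remaining}
 \int_T^{t'}\!\!\int_I\E\big[(V^0_\ell-\E V^0_\ell)^t,\tilde P_\ell\big]\,d\ell\,dt,\qquad\tilde P_\ell(t)=P(t,\ell',\eta-2\ell t).
\end{equation}

Define
\begin{equation}\label{corrector}
 B_\ell=\frac i{2\pi}\int_0^{2\pi}(s-\pi)\,e^{isH}V^0_\ell e^{-isH}\,ds .
\end{equation}
Its diagonal blocks vanish, and $\Pi_nB_\ell\Pi_{n'}=m^{-1}\Pi_nV^0_\ell\Pi_{n'}$ for $m\ne0$. Thus $[H,B_\ell]=V^0_\ell-\E V^0_\ell$, and
\[
 \big[(V^0_\ell-\E V^0_\ell)^t,\tilde P_\ell\big]=-i\partial_t[B_\ell^t,\tilde P_\ell]+i[(\partial_tB_\ell)^t,\tilde P_\ell]+[B_\ell^t,i\partial_t\tilde P_\ell].
\]
The norms of $B_\ell$ and $\partial_tB_\ell$ in $Y$ obey \eqref{slow}. Hence the first two terms cost $\eps_1^2T^{-1+10\delta}$.

For the third term, note that $(\eta-2\ell t)-2\ell't=\eta_t$. The chain rule, \eqref{profile}, \eqref{Gtilde} and \eqref{weight} give
\[
 \omega(\eta-2\ell t)\left\|i\partial_t\tilde P_\ell-[V^t_{\ell'},g(\eta_t)]\right\|_X\lesssim(|\ell|+|\ell'|)\|P\|_\lambda+\|N\|_\lambda\lesssim\eps_1T^{-1+5\delta}.
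\]
This error again costs $\eps_1^2T^{-1+10\delta}$. The operator $g=g(\eta_t)$ is a function of $H$, so $\E[g,\cdot\,]=0$. By the Jacobi identity, what is left of the integrand in \eqref{remaining} is
\[
 \E\big[B_\ell,[V_{\ell'},g]\big]=\E\big[[g,B_\ell],V^1_{\ell'}\big]+\E\big[[g,B_\ell],V^0_{\ell'}\big].
\]
Lemma \ref{sums} gives $\|[g,B_\ell]\|_X\lesssim e^{-\theta|\eta_t|}\|V^0_\ell\|_{H^1}$. Also $\omega(\eta)\lesssim\omega(\eta_t)\omega(2\ell t)\omega(2\ell't)$. So the term with $V^1_{\ell'}$ costs $\eps_1^2T^{-4\delta}$, by \eqref{slow} and \eqref{fast}. The $n$-th diagonal block of the last term is
\[
 \sum_{n'\ne n}\frac{g_n(\eta_t)-g_{n'}(\eta_t)}{n-n'}\ \Pi_n\left(V^0_\ell\Pi_{n'}V^0_{\ell'}-V^0_{\ell'}\Pi_{n'}V^0_\ell\right)\Pi_n .
\]
It changes sign under $\ell\mapsto\ell'$, so its integral over $I$ vanishes. This proves \eqref{null}.

Let $P^{\rm s}$ be as in \eqref{response} with $t_0=0$. Since $r_T$ decreases with $T$, we can sum \eqref{null} over all earlier dyadic intervals. We find
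\begin{equation}\label{diagonal}
 \omega(\eta)\|\E P^{\rm s}(t,k,\eta)\|_X\lesssim\eps_1,\qquad0\le t\le\min\{2T,t_*\},\quad|k|\le r_T .
\end{equation}

4. The static potential does not grow.

Let $k\ne0$ and $t$ be as in \eqref{diagonal}. Put
\[
 \rho=\rho(y(t,k)),\qquad\rho^\circ=\rho(\E y(t,k)),\qquad\rho^{\rm s}=\rho(\E P^{\rm s}(t,k,2kt)).
\]
In this step $*$ denotes convolution in time on $[0,t]$. By \eqref{response}, $\rho^\circ=\rho^{\rm s}+\alpha K*\rho$, where $K$ is the kernel $K_\cJ$ of the diagonal:
\[
 K(t)=-2\sin(k^2t)\sum_n|D_{nn}|^2g_n(2kt),\qquad|k||K(t)|+|\dot K(t)|\lesssim k^2e^{-\kappa t/2}.
\]
For $m\ne0$, Equations \eqref{almostplanar} and \eqref{Lformula} give $y_{nn'}=-\alpha_0\rho\,d_{nn'}+(i\dot y_{nn'}-f_{nn'})/m$. Summing against $\overline{D_{nn'}}$, we get
\[
 \fd\,\rho=\rho^\circ+\dot\beta_1-\beta_2,\qquad\beta_1=i\sum_{m\ne0}\frac{\overline{D_{nn'}}y_{nn'}}m,\qquad\beta_2=\sum_{m\ne0}\frac{\overline{D_{nn'}}f_{nn'}}m .
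\]
Let $\alpha'=\alpha/\fd$. Integrating by parts with $K(0)=0$, we arrive at
\begin{equation}\label{reduced}
 \rho^\circ=\rho^{\rm s}+\rho^{\rm e}+\alpha'K*\rho^\circ,\qquad\rho^{\rm e}=\alpha'\left(\dot K*\beta_1-K\beta_1(0)-K*\beta_2\right).
\end{equation}
By Lemma \ref{sums}, \eqref{hypothesis}, \eqref{almostplanar} and \eqref{weight},
\begin{equation}\label{error}
 \omega(2kt)\|\langle\xi\rangle\rho^{\rm e}(t)\|_{L^2_\xi}\lesssim\eps_1|k|(1+t)^{2\delta}\lesssim\eps_1 .
\end{equation}

Let $\mathcal K$ be the resolvent kernel, defined by $\mathcal K=\alpha'K+\alpha'K*\mathcal K$. This is Equation \eqref{volterra} on the diagonal, with $S_{nn}(t)=-i\alpha'D_{nn}G_{nn}(2kt)$. Here $S(0)=0$. Also $\mathsf s\lesssim\alpha'k^2e^{-3\kappa t/4}$, by \eqref{Gtilde} and $\sum W_{nn}l_n^2<\infty$. Lemma \ref{energy} gives $|\mathcal K(t)|\lesssim|k|e^{-\kappa t/2}$, uniformly in $\xi$. Now $\rho^\circ=\rho^{\rm s}+\rho^{\rm e}+\mathcal K*(\rho^{\rm s}+\rho^{\rm e})$. From \eqref{diagonal}, \eqref{error} and \eqref{static} we conclude that
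\begin{equation}\label{sharpstatic}
 \omega(2kt)\|V^0_k(t)\|_{H^3}\lesssim\eps_1,\qquad t\in J_T,\quad|k|\le r_T .
\end{equation}

5. Closing the estimate.

On $J_T$ split $V_\ell=\mathbf 1_{|\ell|\le r_T}V^0_\ell+\mathbf 1_{|\ell|\le r_T}V^1_\ell+\mathbf 1_{|\ell|>r_T}V_\ell$. Lemma \ref{bilinear}, \eqref{sharpstatic} and Step 1 give $\|N(t)\|_\lambda\le\gamma(t)\|P(t)\|_\lambda$ with
\[
 \gamma(t)\lesssim\frac{\eps_1}T+\int_{|\ell|\le r_T}\omega(2\ell t)\|V^1_\ell\|_Y\,d\ell+\eps_1T^{\delta-1}\vartheta(t).
\]
By \eqref{high} and \eqref{fast}, $\int_{J_T}\gamma\lesssim\eps_1$. On $[0,1]$ we can take $\gamma\lesssim\eps_1$. Proposition \ref{linearbound} and Gr\"onwall's inequality finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
1. Global existence and decay.

Take $\eps_1=4C_0^2\eps$, with $\eps$ so small that $\eps_1\le1$ and $(2+t)^{C\eps_1}\le2(1+t)^\delta$ for all $t\ge0$. Let $t^\sharp$ be the supremum of the times $t_*$ up to which the solution exists and satisfies \eqref{hypothesis}. It is positive by \eqref{local}. For $t_0<t^\sharp$, Proposition \ref{bootstrap} gives $\|P(t_0)\|_{\lambda(t_0)}\le2C_0\eps(1+t_0)^\delta$. If $t^\sharp$ were finite, then \eqref{local}, with $\lambda=\lambda(t_0)$ and $t_0$ close to $t^\sharp$, would extend \eqref{hypothesis} beyond $t^\sharp$. Hence $t^\sharp=\infty$. Part (i) follows from Proposition \ref{bootstrap} and \eqref{physical}.

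\smallskip
2. The asymptotic profile.

All estimates in the proof of Proposition \ref{bootstrap} now hold with $t_*=\infty$ and $\lambda=\lambda_0/2$, and then $\vartheta\le\exp(-cT^{3\delta})$. Thus \eqref{fast} and \eqref{sharpstatic} hold without the restriction on the frequency. Define the real functions
\[
 V^j(t,x,z)=\frac1{2\pi}\int_\R e^{i\ell z}V^j_\ell(t,x)\,d\ell,\qquad j=0,1 .
\]
The two bounds in (ii) follow.

By \eqref{null}, the limit $P_\infty(\eta)=\lim_{t\to\infty}\E P^{\rm s}(t,0,\eta)$ exists, is continuous in $\eta$, and equals $\E\hat Q_0(0,\eta)+O(\eps^2)$. Fix $\eta>0$; negative $\eta$ is treated in the same way. Put $k=\eta/2t$, and write \eqref{reduced} in the variable $\eta'=2ks\in[0,\eta]$. As $t\to\infty$, its kernel converges uniformly to
\[
 K_\infty(\eta')=-\frac{\alpha_0}{2\fd}\,\eta'\sum_n|D_{nn}|^2g_n(\eta').
\]
Its source is bounded in $L^2(\langle\xi\rangle^2d\xi)$, and converges there to $\rho(P_\infty(\eta'))$ for every $\eta'>0$. Indeed, $\rho^{\rm e}\to0$ by \eqref{error}, the times after a fixed dyadic $T$ contribute $O(T^{-\delta})$ by \eqref{null}, and $P^{\rm s}(T,k,\eta')$ is continuous in $k$. By Gr\"onwall's inequality and dominated convergence, $\rho^\circ(t)$ converges to the solution $\rho_\infty(\eta)$ of
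\[
 \rho_\infty(\eta)=\rho(P_\infty(\eta))+\int_0^\eta K_\infty(\eta-\eta')\rho_\infty(\eta')\,d\eta' .
\]
So $V^0_{\eta/2t}(t)$ converges in $H^3$. By \eqref{sharpstatic} and dominated convergence,
\[
 tV^0(t,x,2tu)=\frac1{4\pi}\int_\R e^{i\eta u}V^0_{\eta/2t}(t,x)\,d\eta
\]
converges uniformly to a function $\Phi$. This proves (ii).

If $\Phi=0$, then $\rho_\infty=0$ and hence $\rho(P_\infty(0))=0$. For the data in Remark \ref{sharp}, $\E\hat Q_0(0,0)$ is $\eps$ times a fixed nonnegative operator of positive trace, whose density is nonzero. Thus $\rho(P_\infty(0))\ne0$ for small $\eps$, which proves the remark.

\smallskip
3. Modified scattering.

We use Cook's method with a Dollard phase. Let $\mathcal U(t)$ be the unitary propagator of $h+V(t)$. By uniqueness for the linear equation with a bounded potential, $\Gamma(t)=\mathcal U(t)\Gamma(0)\mathcal U(t)^*$. The operators $\dot\Theta(t)=\E V^0(t,\cdot,2tp)$ are functions of $H$, $p$ and the angular momentum. Hence they commute with each other, with $h$ and with $\Gamma_*$. From \eqref{hypothesis} and \eqref{almostplanar} we have, for $t\ge1$ and $j\le2$,
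\begin{equation}\label{derivs}
 \int_\R|\ell|^j\left(\|V_\ell\|_{L^\infty}+\|V^0_\ell\|_{L^\infty}\right)d\ell\lesssim t^{-1-j+\delta},\qquad\|\partial_tV^0\|_{L^\infty}\lesssim t^{-2+2\delta}.
\end{equation}

Define $B$ on $L^2(\R^3)$ by \eqref{corrector}, with $V^0$ in place of $V^0_\ell$. Then $\|B\|\to0$. The operator $\mathcal W=e^{i\Theta}e^{ith}(1+B)\mathcal U$ satisfies $\dot{\mathcal W}=ie^{i\Theta}e^{ith}\mathcal R\,\mathcal U$, where
\[
 \mathcal R=(\dot\Theta-\E V^0)-V^1+[p^2,B]-i\dot B+\dot\Theta B-BV .
\]
The Weyl relations give $\|(e^{i\ell z}-e^{2i\ell tp})\phi\|\le|\ell|\|(z-2tp)\phi\|+\ell^2t\|\phi\|$. Together with \eqref{derivs}, this yields
\[
 \|\mathcal R\phi\|+\|\mathcal R^*\phi\|\lesssim\|V^1(t)\|_{L^\infty}\|\phi\|+t^{-2+2\delta}\big(\|\phi\|+\|p\phi\|+\|(z-2tp)\phi\|\big).
\]

Let $\varphi$ be a Schwartz function. For $\phi=\mathcal U(t)\varphi$ the last bracket is $O(t^\delta)$, since the Heisenberg derivatives of $p$ and $z-2tp$ are $-\partial_zV$ and $2t\partial_zV$. The same bound holds for $\phi=e^{-ith}e^{-i\Theta}\varphi$, since $\|\partial_p\Theta\|\lesssim t^\delta$. Therefore $\mathcal W$ and $\mathcal W^*$ converge strongly. So do the unitary operators $e^{i\Theta}e^{ith}\mathcal U$ and their adjoints. Their limit $\Omega$ is thus unitary, and (iii) follows.
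\end{proof}

\section{Conclusion}\label{conclusion}

We have proved nonlinear Landau damping for the three dimensional magnetic Hartree equation near the states \eqref{stationary}. Three restrictions remain.

The first is axisymmetry for times beyond $e^{c/\eps}$. Without it, the drift term $[\E V^0,\E P]$ survives in Step 3 of Proposition \ref{bootstrap}. Formally it leads to a nonlinear transverse evolution in the time $\log t$. We do not know whether its solutions stay small, or whether the time scale in Theorem \ref{almost} is optimal.

The second is the presence of the tails. For $\theta=0$, the energy argument gives no damping of the Bernstein waves with $|k|\gg1/t$. Treating $F(h)$ itself seems to require an analysis of the resonances among infinitely many branches.

The third concerns the interaction. We do not know whether the null set $\mathcal N$ can be taken empty, and our estimates degenerate in the Coulomb limit $\mu\to0$.

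\end{document}
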